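\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,cite}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\newenvironment{proof}{\noindent{\em Proof}.}
{\nopagebreak\mbox{}\hfill $\Box$\par\addvspace{0.5cm}}
\newenvironment{altproof}[1]{\noindent{\em Proof of {#1}}.}
{\nopagebreak\mbox{}\hfill $\Box$\par\addvspace{0.5cm}}

\begin{document}
\title{The shape of stable solutions\\
of the interior Bernoulli problem in a convex domain}
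\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider the interior Bernoulli free boundary problem for the
$p$-Laplacian, $1<p<\infty$, in a bounded convex domain of $\R^N$, $N\ge2$.
We show that every stable solution has convex level sets, and that there is at
most one stable solution. Nothing is assumed about the shape or the topology of
the free boundary, and for $p=2$ it may a priori have singular points. In a
convex $C^1$-domain, a stable solution exists precisely when the prescribed
gradient is not smaller than the Bernoulli constant. This settles, in all
dimensions, the part of the Flucher--Rumpf conjecture which concerns stable
solutions. As a consequence, the Alt--Caffarelli functional with constant boundary
values has at most one nonconstant local minimizer in a convex domain, and its
free boundary is convex and analytic in every dimension.
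\end{abstract}

\section{Introduction and main results}
\label{sec:intro}
Let $\Omega\subset\R^N$, $N\ge2$, be a bounded convex domain, and let
$1<p<\infty$ and $\lambda>0$. The interior Bernoulli problem asks for a nonempty
compact set $K\subset\Omega$ and a function $u$ such that
\begin{equation}
\label{eq:P}
\Delta_p u=0\ \text{ in }\Omega\setminus K,\qquad
u=1\ \text{ on }\partial\Omega,\qquad
u=0\ \text{ on }K,\qquad
|\nabla u|=\lambda\ \text{ on }\partial K,
\end{equation}
where $\Delta_pu=\dv(|\nabla u|^{p-2}\nabla u)$. For $p=2$ this is the Euler
equation of the functional
\begin{equation}
\label{eq:J}
J_\lambda(v)=\int_\Omega|\nabla v|^2+\lambda^2\,|\{v>0\}|,
\qquad v\in 1+H^1_0(\Omega),
\end{equation}
of Alt and Caffarelli \cite{AC}. Problem (\ref{eq:P}) has no comparison
principle, and uniqueness fails even in the unit ball. Indeed, for $p=2$ and
$N\ge3$ the concentric ball of radius $r$ gives a solution if and only if
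$\lambda\, r(1-r^{N-2})=N-2$. Above a critical value of $\lambda$ there are two
such radii. The larger one increases with $\lambda$ and gives a stable solution,
while the smaller one decreases and gives an unstable solution. These two
branches are called elliptic and hyperbolic, respectively. Flucher and Rumpf
\cite{FR} conjectured that the solution set has the same structure in every
convex domain. The basic existence result is due to Henrot and Shahgholian. In
its statement, the {\em potential} of a compact set $K\subset\Omega$ is the
function determined by the first three conditions in (\ref{eq:P}).

\begin{Thm} {\rm (see \cite{HS} and also \cite{BS})}
\label{thm:HS}
Let $\Omega$ be a bounded convex domain of class $C^1$. There is a number
$\Lambda=\Lambda(\Omega,p)>0$, the Bernoulli constant, such that
{\rm (\ref{eq:P})} has a classical solution if and only if $\lambda\ge\Lambda$.
For these $\lambda$ there is a classical solution $\bar u$ whose zero set is
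convex and contains every smoothly bounded compact set $K'\subset\Omega$ whose
potential $u'$ satisfies $|\nabla u'|\le\lambda$ on $\partial K'$.
\end{Thm}

This theorem singles out one convex solution, but it does not describe the
others. In particular it does not say whether the solutions obtained by
minimizing (\ref{eq:J}), globally or locally, coincide with $\bar u$. To our
knowledge, for $N\ge3$ it has been open whether these solutions are convex and
whether they are unique. For $N\ge7$ there is also the question of smoothness,
since minimizers with general boundary values can be singular \cite{DJ}. Here we
answer these questions, and we only use that the second variation is nonnegative.

We first fix the class of solutions. Let $u\in C(\overline\Omega)$ be nonnegative
and locally Lipschitz in $\Omega$, with $u=1$ on $\partial\Omega$. Suppose that
$K=\{u=0\}$ is nonempty and that $\Delta_pu=0$ in $D=\Omega\setminus K$. A point
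of $\partial K$ is {\em regular} if, near this point, $\partial K$ is a smooth
hypersurface with $K$ on one side and $D$ on the other, $u|_D$ is smooth up to
$\partial K$, and $|\nabla u|=\lambda$ on $\partial K$. Let $\Gamma$ be the set
of regular points, and let $S=\partial K\setminus\Gamma$. We call $u$ a
{\em classical solution} if $S=\varnothing$. For $p\ne2$, a {\em solution} of
(\ref{eq:P}) is by definition a classical one. For $p=2$ we only require that
\begin{equation}
\label{eq:S}
\cH^{N-2}(S)=0\qquad\text{and}\qquad S\cap\partial(\conv K)=\varnothing .
\end{equation}
Nonconstant local minimizers of (\ref{eq:J}) are solutions in this sense, see
Lemma~\ref{lem:min}.

For a solution $u$ we put $M=\Gamma\cup\{x\in D:\nabla u(x)\ne0\}$. On $M$ we
define
$$
\nu=\frac{\nabla u}{|\nabla u|},\qquad H=\dv\nu,\qquad
a=|\nabla u|^{p-2}\bigl(I+(p-2)\,\nu\otimes\nu\bigr).
$$
Thus, on $\Gamma$, $\nu$ is the outward normal of $K$ and $H$ is the sum of the
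principal curvatures. Let $\cT$ be the space of Lipschitz functions with compact
support in $M$; they need not vanish on $\Gamma$. We say that $u$ is
{\em stable} if $Q(\psi,\psi)\ge0$ for all $\psi\in\cT$, where
\begin{equation}
\label{eq:Q}
Q(\psi,\eta)=\int_D a\nabla\psi\cdot\nabla\eta
-\lambda^{p-2}\int_\Gamma H\psi\eta .
\end{equation}
For $p=2$ this is the usual stability inequality, see \cite{CJK,JS}. Our main
result is the following.

\begin{Thm}
\label{thm:main}
Let $\Omega\subset\R^N$, $N\ge2$, be a bounded convex domain, and let
$1<p<\infty$, $\lambda>0$.
\begin{itemize}
\item[{\rm (a)}] Every stable solution $u$ of {\rm (\ref{eq:P})} is classical,
and the sets $\{u\le t\}$, $0\le t<1$, are convex.
\item[{\rm (b)}] If $u$ is a stable solution and $w$ is any solution of
{\rm (\ref{eq:P})} with a parameter $\lambda'\le\lambda$, then $u\le w$.
\item[{\rm (c)}] Problem {\rm (\ref{eq:P})} has at most one stable solution.
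\item[{\rm (d)}] If $\Omega$ is of class $C^1$, then a stable solution exists if
and only if $\lambda\ge\Lambda$, and it is the function $\bar u$ of\/
{\rm Theorem~\ref{thm:HS}}.
\end{itemize}
\end{Thm}

For the variational problem we deduce the next theorem. Local minimality refers
to the $H^1$-norm, and the {\em capacity} of a compact set $F\subset\Omega$ is
the Dirichlet integral of its potential.

\begin{Thm}
\label{thm:min}
Let $\Omega\subset\R^N$, $N\ge2$, be a bounded convex domain, and let $p=2$.
\begin{itemize}
\item[{\rm (a)}] For every $\lambda>0$, the functional $J_\lambda$ has at most
one nonconstant local minimizer. Its zero set is a convex body with analytic
boundary.
\item[{\rm (b)}] There is $\lambda_*>0$ such that $J_\lambda$ has exactly one
global minimizer for $\lambda\ne\lambda_*$ and exactly two for
$\lambda=\lambda_*$. The constant $1$ is a global minimizer if and only if
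$\lambda\le\lambda_*$.
\item[{\rm (c)}] Let $m_*$ be the volume of the zero set of the nonconstant
minimizer of $J_{\lambda_*}$, and let $m_*\le m<|\Omega|$. Among the compact
subsets of $\Omega$ of volume $m$ there is, up to null sets, exactly one of least
capacity, and it is convex.
\end{itemize}
\end{Thm}

\begin{Rem}
{\rm
(i) Except in Theorem~\ref{thm:main}(d), we need no regularity of
$\partial\Omega$, and strict convexity is never needed. The set $K$ is not
assumed to be connected.

(ii) Stability is meant in the nonstrict sense. Thus degenerate solutions are
included, and so is the value $\lambda=\Lambda$.

(iii) If a classical solution lies on a smooth branch whose zero sets increase
with $\lambda$, then $-\partial_\lambda u$ is a positive supersolution of the
linearized problem, so that $u$ is stable. Hence there is only one such branch,
as predicted in \cite{FR}.

(iv) We do not prove the whole conjecture of \cite{FR}. Theorem~\ref{thm:main}
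shows that all solutions other than $\bar u$ are unstable, but it does not count
them. Likewise, Theorem~\ref{thm:min}(c) says nothing about volumes below $m_*$.}
\end{Rem}

Let us comment on related work. Uniqueness and monotonicity results within the
class of convex solutions were obtained by Acker \cite{Ac}. Cardaliaguet and
Tahraoui \cite{CT} proved uniqueness at the critical value $\lambda=\Lambda$ for
$p=2$, and Bianchini and Salani \cite{BS} did so for general $p$, together with a
Brunn--Minkowski inequality for $\Lambda$. Henrot and Onodera \cite{HO}
constructed local families of elliptic and hyperbolic solutions near a
nondegenerate one. For methods which are special to the plane we refer to
\cite{FR} and the references therein.

We now outline the proof. The directional derivatives of $u$ solve the linearized
problem, but they do not vanish on $\partial\Omega$. Given a second solution $w$,
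we let the direction depend on the point and consider
\begin{equation}
\label{eq:phi}
\phi(x)=\max\bigl\{\nabla u(x)\cdot(y-x)\::\:y\in\Omega,\ w(y)\le u(x)\bigr\}.
\end{equation}
This function is a subsolution of the linearized problem, including the condition
on the free boundary, and $\phi^+$ vanishes on $\partial\Omega$ because $\Omega$
is convex. If $u$ is stable, then $\phi^+$ has to be a solution. If it did not
vanish, $w$ would be a dilation of $u$ by a factor larger than one, which is
impossible. The inequality $\phi\le0$ yields convexity when $w=u$, and the
comparison (b) in general.

The idea of testing stability with a two-point function is due to De Philippis
and Goldman \cite{DG}, who used $\max_y\nu(x)\cdot(y-x)$ on hypersurfaces of
prescribed mean curvature. Comparing points with parallel gradients is classical
in the study of convex rings, see Gabriel \cite{Ga} and Lewis \cite{Le}, and a
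related two-point function on the level sets of harmonic functions appears in
Weinkove \cite{We}.

Section~\ref{sec:sub} contains the subsolution property of $\phi$. Parts
(a)--(c) of Theorem~\ref{thm:main} are proved in Section~\ref{sec:convex}, and
part (d) in Section~\ref{sec:exist}. In Section~\ref{sec:min} we derive
Theorem~\ref{thm:min}. The appendix lists the properties of $p$-harmonic
functions which we use, and it contains a lemma on $\nabla u$ near a convex,
possibly nonsmooth boundary.

We write $K_w$, $D_w$, $\Gamma_w$ for the sets associated with a solution $w$,
and $D^2u$ for the Hessian of $u$. By the maximum principle, every component of
$D$ reaches $\partial\Omega$. Since $\partial\Omega$ is connected, $D$ is
connected, and $0<u<1$ in $D$.

\section{A subsolution of the linearized problem}
\label{sec:sub}
In this section $u$ and $w$ are solutions of (\ref{eq:P}) with parameters
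$\lambda$ and $\lambda'\le\lambda$, and $\phi$ is defined on $D\cup\Gamma$ by
(\ref{eq:phi}). Stability is not needed yet. We prove the following.

\begin{Prop}
\label{prop:sub}
The function $\phi$ is locally Lipschitz on $M$, and $Q(\phi,\eta)\le0$ for every
nonnegative $\eta\in\cT$.
\end{Prop}

Let $M^\circ=M\setminus\Gamma$ and $L\psi=\dv(a\nabla\psi)$. We write
$L\psi=\tr(aD^2\psi)+b\cdot\nabla\psi$. Since
$a\nabla u=(p-1)|\nabla u|^{p-2}\nabla u$, the equation $\Delta_pu=0$ and its
derivatives give
\begin{equation}
\label{eq:id}
\tr(aD^2u)=0,\qquad Lu=0,\qquad b\cdot\nabla u=0,\qquad Lu_{x_k}=0
\qquad\text{in }M^\circ .
\end{equation}
On $\Gamma$ the function $|\nabla u|$ is constant, and therefore
\begin{equation}
\label{eq:bdry}
D^2u\,\nabla u=u_{\nu\nu}\nabla u,\qquad (p-1)u_{\nu\nu}=-\lambda H
\qquad\text{on }\Gamma,
\end{equation}
where $u_{\nu\nu}=D^2u\,\nu\cdot\nu$. We begin with the points where the maximum
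in (\ref{eq:phi}) can be attained. Let $\cC$ be the set of all $y\in\Omega$ for
which there is a unit vector $e$ with
\begin{equation}
\label{eq:contact}
e\cdot(z-y)\le0\qquad\text{whenever }w(z)\le w(y).
\end{equation}

\begin{Lem}
\label{lem:contact}
\begin{itemize}
\item[{\rm (a)}] If {\rm (\ref{eq:contact})} holds, then
$y\in D_w\cup\Gamma_w$, and $\nabla w(y)$ is a positive multiple of $e$.
\item[{\rm (b)}] For $t<1$ the set $\cC\cap\{w\le t\}$ is compact.
\item[{\rm (c)}] The function $\phi$ is bounded and continuous on
$D\cup\Gamma$.
\end{itemize}
\end{Lem}

\begin{proof}
(a) If $w(y)>0$, this follows from Hopf's lemma (Lemma~\ref{lem:hopf}). If
$w(y)=0$, then $y\in K_w\cap\partial(\conv K_w)$. By (\ref{eq:S}), $y$ is a
regular point, and $e$ is the outward normal of $K_w$ at $y$.

(b), (c) By the strong minimum principle, $\{w\le t\}$ is the closure of
$\{w<t\}$ for $0<t<1$. Hence the compact sets $\{w\le t\}$ depend continuously on
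$t\in[0,1)$ in the Hausdorff metric. This shows that (\ref{eq:contact}) is
preserved under limits and that $\phi$ is continuous. Moreover, $\nabla u$ is
bounded by Lemma~\ref{lem:outer}.
\end{proof}

Let $x\in M$, and let $y$ be a {\em maximizer for $x$}, that is, a point where
the maximum in (\ref{eq:phi}) is attained. Then $w(y)=u(x)$, and
(\ref{eq:contact}) holds with $e=\nu(x)$. Hence $y\in\cC$ and
\begin{equation}
\label{eq:sigma}
\nabla u(x)=\sigma\nabla w(y)\qquad\text{for some }\sigma=\sigma(x,y)>0 .
\end{equation}
By Lemma~\ref{lem:contact}, $\sigma$ is bounded as long as $x$ stays in a compact
subset of $M$. If in addition $u(x)\to0$, then $y$ approaches the compact set
$\cC\cap K_w\subset\Gamma_w$. Thus
\begin{equation}
\label{eq:sigmalim}
\sigma\to\lambda/\lambda'\ge1\quad\text{as }u(x)\to0,
\quad\text{uniformly on compact subsets of }M .
\end{equation}

\begin{Lem}
\label{lem:barrier}
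Let $x_0\in M^\circ$, and let $y_0$ be a maximizer for $x_0$. Put
$\sigma=\sigma(x_0,y_0)$, $U=D^2u(x_0)$ and $W=D^2w(y_0)$. Let $P$ be an
$N\times N$ matrix with $P^T\nu(x_0)=0$. Then there is a smooth function
$\phi_P\le\phi$, defined near $x_0$, such that $\phi_P(x_0)=\phi(x_0)$ and
\begin{align}
\nabla\phi_P(x_0)&=U(y_0-x_0)+(\sigma-1)\nabla u(x_0),\label{eq:grad}\\
L\phi_P(x_0)&=2\tr\bigl(a(U-\sigma^2W)P\bigr)-\sigma\tr\bigl(aP^TWP\bigr),
\label{eq:Lphi}
\end{align}
where $a=a(x_0)$.
\end{Lem}

\begin{proof}
Let $e=\nu(x_0)$ and $A=\sigma I+P$. Since $\nabla w(y_0)\cdot e>0$, the implicit
function theorem provides a smooth function $\tau$ near $x_0$ such that
$\tau(x_0)=0$ and
$$
w(Y(x))=u(x),\qquad\text{where}\quad Y(x)=y_0+A(x-x_0)+\tau(x)e .
$$
We have $A^T\nabla w(y_0)=\nabla u(x_0)$. Differentiating once and twice, we
therefore get
$$
\nabla\tau(x_0)=0,\qquad |\nabla w(y_0)|\,D^2\tau(x_0)=U-A^TWA .
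$$
Let $X(x)=Y(x)-x$ and $\phi_P=\nabla u\cdot X$. Since $Y(x)$ is admissible in
(\ref{eq:phi}), we have $\phi_P\le\phi$, with equality at $x_0$. At $x_0$ the
Jacobian matrix of $X$ is $A-I$, and
$(A-I)^T\nabla u=(\sigma-1)\nabla u$. This gives (\ref{eq:grad}). By the product
rule and (\ref{eq:id}), at $x_0$ we have
\begin{align*}
L\phi_P&=\sum_kX_k\,Lu_{x_k}+2\tr\bigl(aU(A-I)\bigr)
+(\sigma-1)\,b\cdot\nabla u+|\nabla u|\tr(aD^2\tau)\\
&=2\tr(aUP)-\sigma\tr(aA^TWA).
\end{align*}
The vectors $\nabla w(y_0)$ and $\nabla u(x_0)$ have the same direction, so the
equation $\Delta_pw(y_0)=0$ says that $\tr(aW)=0$. Hence
$\tr(aA^TWA)=2\sigma\tr(aWP)+\tr(aP^TWP)$, and (\ref{eq:Lphi}) follows.
\end{proof}

\begin{altproof}{{\rm Proposition~\ref{prop:sub}} (completed)}
We apply Lemma~\ref{lem:barrier} with $P=0$, so that $L\phi_0(x_0)=0$. If $x_0$
ranges over a compact subset of $M^\circ$, then $y_0$ ranges over a compact
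subset of $\{y\in D_w:\nabla w(y)\ne0\}$. The functions $\phi_0$ are then defined
on balls of a fixed radius and are uniformly bounded in $C^2$. Consequently
$\phi$ is locally semiconvex in $M^\circ$. Its distributional Hessian is a
measure whose singular part is nonnegative, and by Alexandrov's theorem $\phi$ is
twice differentiable almost everywhere, see \cite[Chapter 6]{EG}. At every such
point $x_0$ we have $L\phi(x_0)\ge L\phi_0(x_0)=0$. Hence
\begin{equation}
\label{eq:distr}
L\phi\ge0\qquad\text{in $M^\circ$, in the sense of distributions.}
\end{equation}
Moreover, if $\phi$ is differentiable at $x\in M^\circ$ and $y$ is any maximizer
for $x$, then (\ref{eq:grad}) yields
\begin{equation}
\label{eq:gradphi}
\nabla\phi(x)=D^2u(x)(y-x)+(\sigma-1)\nabla u(x).
\end{equation}
Thus $\nabla\phi$ is locally bounded up to $\Gamma$, and $\phi$ is locally
Lipschitz on $M$.

Let $\eta\in\cT$, $\eta\ge0$, and let $\chi_\delta=\min\{u/\delta,1\}$ for
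$\delta>0$. Since $\eta\chi_\delta$ vanishes on $\Gamma$, it is an admissible
test function in (\ref{eq:distr}), and
\begin{equation}
\label{eq:delta}
\int_D\chi_\delta\,a\nabla\phi\cdot\nabla\eta
+\frac{p-1}{\delta}\int_{\{0<u<\delta\}}\eta\,|\nabla u|^{p-2}\,
\nabla u\cdot\nabla\phi\le0 .
\end{equation}
By (\ref{eq:gradphi}), (\ref{eq:bdry}) and (\ref{eq:sigmalim}), almost everywhere
on the support of $\eta$ we have
$$
\nabla u\cdot\nabla\phi=D^2u\,\nabla u\cdot(y-x)+(\sigma-1)|\nabla u|^2
\ge u_{\nu\nu}\,\phi-o(1)\qquad\text{uniformly as }u\to0 .
$$
By the coarea formula, the lower limit of the second term in (\ref{eq:delta}) as
$\delta\to0$ is therefore at least
$$
(p-1)\lambda^{p-3}\int_\Gamma u_{\nu\nu}\,\phi\eta
=-\lambda^{p-2}\int_\Gamma H\phi\eta .
$$
We conclude that $Q(\phi,\eta)\le0$.
\end{altproof}

\section{Convexity and uniqueness of stable solutions}
\label{sec:convex}
We keep the notation of Section~\ref{sec:sub}. Parts (a)--(c) of
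Theorem~\ref{thm:main} will follow from the next proposition.

\begin{Prop}
\label{prop:sign}
If $u$ is stable, then $\phi\le0$ in $D$.
\end{Prop}

The first step is the only one in which stability is used.

\begin{Lem}
\label{lem:sol}
If $u$ is stable, then $L\phi^+=0$ in $M^\circ$.
\end{Lem}

\begin{proof}
For $\eps>0$ let $\psi_\eps=(\phi-\eps u)^+$. By Lemma~\ref{lem:outer}, this
function vanishes near $\partial\Omega$. Since
$|\phi|\le|\nabla u|\diam\Omega$, it also vanishes near every critical point of
$u$ in $D$.

If $S=\varnothing$, we put $\zeta_k\equiv1$. Otherwise $p=2$ and $a=I$, and $S$ is
a compact set with $\cH^{N-2}(S)=0$. Covering $S$ by finitely many small balls
with $\sum_ir_i^{N-2}<1/k$, we find Lipschitz functions $0\le\zeta_k\le1$ which
vanish near $S$, are equal to $1$ where $\dist(x,S)\ge1/k$, and satisfy
$\int|\nabla\zeta_k|^2\to0$. In both cases $\zeta_k\psi_\eps\in\cT$, and
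\begin{equation}
\label{eq:split}
Q(\zeta_k\psi_\eps,\zeta_k\psi_\eps)
=Q(\phi,\zeta_k^2\psi_\eps)-\eps\,Q(u,\zeta_k^2\psi_\eps)
+\int_D\psi_\eps^2\,a\nabla\zeta_k\cdot\nabla\zeta_k .
\end{equation}
The first term on the right is nonpositive by Proposition~\ref{prop:sub}, and the
last one tends to zero as $k\to\infty$. Integration by parts gives
$$
-Q(u,\zeta_k^2\psi_\eps)=(p-1)\lambda^{p-1}\int_\Gamma\zeta_k^2\psi_\eps
\le(p-1)\lambda^{p-1}\cH^{N-1}(\Gamma)\sup|\phi|=:C .
$$
Here $C<\infty$. Indeed, $u$ is $p$-subharmonic in $\Omega$, so that $\Delta_pu$
is a Radon measure, and its restriction to $\Gamma$ is
$\lambda^{p-1}\cH^{N-1}$.

Now let $\eta\in C_c^\infty(M^\circ)$. Since $Q$ is nonnegative on $\cT$, it
satisfies the Cauchy--Schwarz inequality. Together with (\ref{eq:split}) this
yields
$$
Q(\psi_\eps,\eta)^2=\lim_{k\to\infty}Q(\zeta_k\psi_\eps,\eta)^2
\le C\eps\,Q(\eta,\eta).
$$
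Since $Q(\psi_\eps,\eta)=-\int\psi_\eps L\eta$, we obtain
$\int\phi^+L\eta=0$ as $\eps\to0$.
\end{proof}

\begin{altproof}{{\rm Proposition~\ref{prop:sign}} (completed)}
Suppose that $\phi$ is positive at some point of $D$. This point belongs to a
component $G$ of $M^\circ$. By Lemma~\ref{lem:sol} and the strong maximum
principle, $\phi>0$ and $L\phi=0$ in $G$. The coefficients of $L$ are analytic in
$G$, and hence so is $\phi$.

We first claim that
\begin{equation}
\label{eq:equal}
D^2u(x)=\sigma^2D^2w(y)\qquad\text{for every $x\in G$ and every maximizer $y$
for $x$.}
\end{equation}
Indeed, the functions $\phi_P$ touch $\phi$ from below at $x$, so
$L\phi_P(x)\le0$ for all admissible $P$. Hence the term in (\ref{eq:Lphi}) which
is linear in $P$ vanishes. Put $E=U-\sigma^2W$. Choosing $P=zq^T$ with
$z\perp\nu(x)$ and $q\in\R^N$, we get $q\cdot aEz=0$, and thus $Ez=0$. As $E$ is
symmetric, it is a multiple of $\nu\otimes\nu$. Since $\tr(aE)=0$, we conclude
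that $E=0$.

Next we claim that the matrix
$$
\mathcal B=\begin{pmatrix}D^2u&\nabla u\\ \nabla u^T&0\end{pmatrix}
$$
is invertible at some point of $G$. This means that the level set of $u$ through
this point has nonzero Gauss curvature there. If $p=2$, the critical set of the
nonconstant harmonic function $u$ is an analytic set of dimension at most $N-2$.
It does not disconnect $D$, so $G=M^\circ$. We may then take a point of
$\{u\le1/2\}$ which is farthest from the origin; it lies in $M^\circ$ by
Lemma~\ref{lem:hopf}. If $p\ne2$, then $\Gamma=\partial K$ is a compact smooth
hypersurface. The closure of $G$ meets $\Gamma$. Otherwise $\phi$ would tend to
zero at every point of $\partial G$, by Lemma~\ref{lem:outer} and because
$\nabla u=0$ on $\partial G\cap D$, and this contradicts the maximum principle.
Hence $G$ contains a one-sided neighborhood of a component of $\Gamma$. This
component has a point of nonzero Gauss curvature, and the claim follows by
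continuity.

Let $O\subset G$ be an open ball in which $\mathcal B$ is invertible. By
(\ref{eq:gradphi}) and (\ref{eq:phi}),
$$
\mathcal B\begin{pmatrix}y-x\\ \sigma-1\end{pmatrix}
=\begin{pmatrix}\nabla\phi\\ \phi\end{pmatrix}\qquad\text{in }O .
$$
Hence, for $x\in O$, the maximizer $y=y(x)$ is unique, and $y$ and $\sigma$ are
smooth functions of $x$. We differentiate the identities
$\nabla u(x)=\sigma\nabla w(y)$ and $u(x)=w(y)$ in a direction $q$. Using
(\ref{eq:equal}), we obtain
$$
D^2u\,(\partial_qy-\sigma q)+(\partial_q\sigma)\nabla u=0,\qquad
\nabla u\cdot(\partial_qy-\sigma q)=0 .
$$
Since $\mathcal B$ is invertible, $\partial_q\sigma=0$ and
$\partial_qy=\sigma q$. Thus there are $\sigma_0>0$ and $c\in\R^N$ such that
$y(x)=Tx:=\sigma_0x+c$ in $O$. By analyticity,
\begin{equation}
\label{eq:affine}
\phi(x)=\nabla u(x)\cdot(Tx-x)\qquad\text{for all }x\in G .
\end{equation}

Let $V$ be the interior of the set $\{x\in G: Tx\in\Omega,\ w(Tx)=u(x)\}$. It
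contains $O$, and we show that it is relatively closed in $D$. Let $x_k\in V$ and
$x_k\to x\in D$. By (\ref{eq:affine}), $Tx_k$ is a maximizer for $x_k$, so that
$Tx_k\in\cC$. Lemma~\ref{lem:contact} shows that $Tx\in\cC\cap D_w$ and
$\nabla w(Tx)\ne0$. Passing to the limit in
$\nabla u(x_k)=\sigma_0\nabla w(Tx_k)$, we get $\nabla u(x)\ne0$, and hence
$x\in G$. The functions $u$ and $w\circ T$ are analytic in a ball around $x$, and
they agree on a nonempty open subset of this ball. So $x\in V$.

Since $D$ is connected, $V=G=D$. In particular $T(D)\subset\Omega$. As
$\diam D=\diam\Omega$, this forces $\sigma_0\le1$. On the other hand, $\{u=1/2\}$
is now a compact smooth hypersurface contained in $G$, and by (\ref{eq:affine})
and the divergence theorem
$$
0<\int_{\{u=1/2\}}(Tx-x)\cdot\nu=N(\sigma_0-1)\,|\{u<1/2\}| .
$$
This contradiction proves the proposition.
\end{altproof}

\begin{altproof}{{\rm Theorem~\ref{thm:main}(a)--(c)}}
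Let $u$ be stable, and let $w$ be a solution with parameter
$\lambda'\le\lambda$. We show that
\begin{equation}
\label{eq:incl}
\conv\{w\le t\}\subset\{u\le t\}\qquad\text{for }0<t<1 .
\end{equation}
Let $z\in\Omega$ with $u(z)>t$, and let $x$ be a point of $\{u\le t\}$ nearest to
$z$. Then $u(x)=t$, and by Lemma~\ref{lem:hopf} the vector $\nabla u(x)$ is a
positive multiple of $z-x$. Since $\phi(x)\le0$, the set $\{w\le t\}$ lies in the
half-space $\{y:(z-x)\cdot(y-x)\le0\}$, which does not contain $z$. This proves
(\ref{eq:incl}).

Part (b) is an immediate consequence, and (c) follows from (b). Taking $w=u$, we
see that $\{u\le t\}$ is convex for $0<t<1$. Hence $K$, the intersection of these
sets, is convex as well. Then $\partial K=\partial(\conv K)$, so that
$S=\varnothing$ by (\ref{eq:S}). This gives (a).
\end{altproof}

\section{Existence of stable solutions}
\label{sec:exist}
Here we prove Theorem~\ref{thm:main}(d). By part (a) and Theorem~\ref{thm:HS},
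there is no stable solution for $\lambda<\Lambda$. In view of part (c), it
remains to show the following.

\begin{Prop}
\label{prop:exist}
Let $\Omega$ be of class $C^1$, and let $\lambda\ge\Lambda$. Then the solution
$u=\bar u$ of\/ {\rm Theorem~\ref{thm:HS}} is stable.
\end{Prop}

\begin{proof}
Since $K$ and $\Omega$ are convex, Lewis' theorem \cite{Le} shows that the
sublevel sets of $u$ are convex and that $\nabla u\ne0$ in $D$. Suppose that $u$
is not stable. Then, for some $t<1$, the form $Q$ takes a negative value on the
space of functions in $H^1(R)$ which vanish on $\{u=t\}$, where $R$ is the smooth
ring $\{0<u<t\}$. We minimize $Q(\psi,\psi)$ in this space under the constraint
$\int_R\psi^2+\int_\Gamma\psi^2=1$. This gives a number $\mu>0$ and a function
$\psi\in C^\infty(\overline R)$, positive on $R\cup\Gamma$ and zero on
$\{u=t\}$, such that
$$
L\psi=\mu\psi\quad\text{in }R,\qquad
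\lambda^{p-2}\bigl((p-1)\partial_\nu\psi+H\psi\bigr)=\mu\psi\quad\text{on }\Gamma.
$$
We fix $\delta>0$ so small that $g=\psi-\delta$ satisfies
\begin{equation}
\label{eq:g}
g>0\quad\text{and}\quad(p-1)\partial_\nu g+Hg>0\qquad\text{on }\Gamma .
\end{equation}
For small $\eps>0$ we have $\Delta_p(u-\eps g)=-\eps\mu\psi+O(\eps^2)<0$ on
$\{\psi\ge\delta/2\}$. Hence the function $u_\eps$ which equals
$\min\{u,u-\eps g\}$ in $R$ and $u$ in $D\setminus R$ is $p$-superharmonic in
$D$. The set $K'=K\cup\{u_\eps\le0\}$ contains $K$ in its interior. Its boundary
is smooth and consists of the points $x+s(x)\nu(x)$, $x\in\Gamma$, where
$s=\eps g/\lambda+O(\eps^2)$. At these points, by (\ref{eq:bdry}) and
(\ref{eq:g}),
$$
|\nabla u_\eps|=\lambda+s\,u_{\nu\nu}-\eps\,\partial_\nu g+O(\eps^2)
=\lambda-\eps\Bigl(\partial_\nu g+\frac{Hg}{p-1}\Bigr)+O(\eps^2)<\lambda .
$$
The potential $u'$ of $K'$ satisfies $0\le u'\le u_\eps$ in
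$\Omega\setminus K'$ by the comparison principle, so that $|\nabla u'|<\lambda$
on $\partial K'$. Theorem~\ref{thm:HS} now gives $K'\subset K$, a contradiction.
\end{proof}

\section{Minimizers in the case $p=2$}
\label{sec:min}
In this section $p=2$, and we prove Theorem~\ref{thm:min}. The following lemma
collects known facts in the form we need.

\begin{Lem}
\label{lem:min}
Every nonconstant local minimizer $u$ of $J_\lambda$ is a stable solution of
{\rm (\ref{eq:P})}.
\end{Lem}

\begin{proof}
Comparison with $u+\eps u^-$, where $u^-=\max\{-u,0\}$, shows that $u\ge0$.
Suppose that $v\in1+H^1_0(\Omega)$ agrees with $u$ outside a ball $B_r$ and that
$J_\lambda(v)\le J_\lambda(u)$. Then
$\int_{B_r\cap\Omega}|\nabla v|^2\le\int_{B_r\cap\Omega}|\nabla u|^2
+\lambda^2|B_r|$, so $v$ is close to $u$ in $H^1$ if $r$ is small. Hence $u$ is
an absolute minimizer with respect to perturbations in small balls, and the
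regularity theory for minimizers applies. Thus $u\in C(\overline\Omega)$
\cite[Chapter 7]{Gi}, and $u$ is locally Lipschitz in $\Omega$ and harmonic in
$\{u>0\}$ \cite{AC}. In particular $K\ne\varnothing$, since $u\not\equiv1$. The
set $K$ has positive lower density at its boundary points, and a boundary point
is regular if some blow-up limit there has the form $\lambda(x\cdot e)^+$
\cite{AC,KN}. Blow-up limits are nonzero and homogeneous of degree one, the
rescaled positivity sets converge in $L^1_{\rm loc}$, and $S$ is empty for $N=2$
and has dimension at most $N-3$ otherwise, see \cite{Ws,Ve}.

At a point of $K\cap\partial(\conv K)$, a blow-up limit is therefore positive and
harmonic in an open half-space. Since it is homogeneous of degree one, the
strict domain monotonicity of the first Dirichlet eigenvalue on the sphere shows
that this half-space is a component of its positivity set, and that a further
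component could only be the opposite half-space. The latter is excluded by the
density estimate. So the point is regular, and (\ref{eq:S}) holds.

To check stability, let $\psi\in C_c^\infty(\Omega\setminus S)$, $\psi\ge0$, and
let $v_\eps=(u-\eps\psi)^+$ for $\eps>0$. Then $v_\eps\to u$ in $H^1$ as
$\eps\to0$. The set $\{0<u\le\eps\psi\}$ is a layer over $\Gamma$ of width
$$
s=\frac{\eps\psi}{\lambda}+\frac{\eps^2}{\lambda^2}
\Bigl(\psi\,\partial_\nu\psi+\frac12H\psi^2\Bigr)+O(\eps^3).
$$
In normal coordinates, the product of $|\nabla u-\eps\nabla\psi|^2+\lambda^2$ and
the volume element equals $2\lambda^2-2\eps\lambda\,\partial_\nu\psi+O(\eps^2)$
in this layer, by (\ref{eq:bdry}). The integral over the layer is thus
$\int_\Gamma(2\eps\lambda\psi+\eps^2H\psi^2)+O(\eps^3)$. Since
$\int_D\nabla u\cdot\nabla\psi=-\lambda\int_\Gamma\psi$, we obtain
$$
J_\lambda(v_\eps)-J_\lambda(u)=\eps^2Q(\psi,\psi)+O(\eps^3).
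$$
Hence $Q(\psi,\psi)\ge0$. By approximation, and because
$Q(|\psi|,|\psi|)=Q(\psi,\psi)$, this holds for all $\psi\in\cT$.
\end{proof}

\begin{altproof}{{\rm Theorem~\ref{thm:min}}}
(a) This follows from Lemma~\ref{lem:min} and Theorem~\ref{thm:main}(a),(c).
The regular part of the free boundary is analytic by \cite{KN}.

(b) Global minimizers exist for every $\lambda$, see \cite{AC}. We have
$J_\lambda(v)-J_\lambda(1)=\int|\nabla v|^2-\lambda^2|\{v\le0\}|$. Let
$\lambda_*^2$ be the infimum of $\int|\nabla v|^2/|\{v\le0\}|$ over all
$v\in1+H_0^1(\Omega)$ with $|\{v\le0\}|>0$. By Sobolev's inequality there is
$q>2$ such that
\begin{equation}
\label{eq:sob}
|\{v\le0\}|^{2/q}\le\|1-v\|_{L^q}^2\le C\int_\Omega|\nabla v|^2 ,
\end{equation}
and so $\lambda_*>0$. The constant $1$ is a minimizer if and only if
$\lambda\le\lambda_*$, and it is the only one for $\lambda<\lambda_*$. For
$\lambda>\lambda_*$ the minimizer is unique by (a). We denote it by $u_\lambda$
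and its zero set by $K_\lambda$.

Since $\int|\nabla u_\lambda|^2\le\lambda^2|K_\lambda|$, it follows from
(\ref{eq:sob}) that $|K_\lambda|$ is bounded away from zero for bounded
$\lambda$. Let $\lambda_k>\lambda_*$ and $\lambda_k\to\lambda\ge\lambda_*$. A
subsequence of $(u_{\lambda_k})$ converges weakly in $H^1$ and almost everywhere.
Both terms in (\ref{eq:J}) are lower semicontinuous under this convergence. So
the limit minimizes $J_\lambda$, and its zero set has positive measure. For
$\lambda=\lambda_*$ this gives a nonconstant minimizer $u_{\lambda_*}$, and by
(a) there is no other one.

(c) In the preceding argument the minimal energies converge. Hence both terms in
(\ref{eq:J}) converge separately, and $\lambda\mapsto|K_\lambda|$ is continuous
on $[\lambda_*,\infty)$. Comparison with functions which vanish on a large
compact subset of $\Omega$ shows that $|K_\lambda|\to|\Omega|$ as
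$\lambda\to\infty$. So $m=|K_\lambda|$ for some $\lambda\ge\lambda_*$. Let
$F\subset\Omega$ be compact with $|F|=m$, and let $v$ be its potential. Then
$$
\int_\Omega|\nabla v|^2+\lambda^2(|\Omega|-m)\ \ge\ J_\lambda(v)\ \ge\
J_\lambda(u_\lambda)=\int_\Omega|\nabla u_\lambda|^2+\lambda^2(|\Omega|-m).
$$
Thus the convex set $K_\lambda$ has least capacity. If equality holds, then
$v=u_\lambda$ by (a). Hence $F$ is contained in $K_\lambda$ up to a null set, and
both sets have volume $m$.
\end{altproof}

\section{Appendix}
\label{sec:appendix}
We use the following standard properties of $p$-harmonic functions, see
\cite{Le,T1,T2}. They obey the weak comparison principle and the strong maximum
principle, they satisfy interior $C^{1,\alpha}$-estimates, and they are analytic
where the gradient does not vanish. We also need Hopf's lemma, which follows by
comparison with a radial solution in an annulus.

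\begin{Lem}
\label{lem:hopf}
Let $v$ be $p$-harmonic near a point $x$, and let $B$ be an open ball with center
$z$ and $x\in\partial B$. If $v>v(x)$ at all points of $B$ close to $x$, then
$\nabla v(x)$ is a positive multiple of $z-x$.
\end{Lem}

The convexity of $\Omega$ enters the proof of Proposition~\ref{prop:sign} through
the next lemma. For smooth $\Omega$ it is evident, since $\nabla u$ is then a
positive multiple of the outward normal on $\partial\Omega$.

\begin{Lem}
\label{lem:outer}
Let $\Omega$ be a bounded convex domain, and let $u$ be a solution of
{\rm (\ref{eq:P})}. Then $\nabla u$ is bounded in $D$, and
$$
\ell:=\limsup_{\dist(x,\partial\Omega)\to0}\ \max_{y\in\overline\Omega}\,
\nabla u(x)\cdot(y-x)\le0 .
$$
\end{Lem}

\begin{proof}
Fix $0<\delta<\dist(K,\partial\Omega)$. Every point of $\partial\Omega$ is
touched by an exterior ball $B_1(z)$. In $\Omega\cap B_{1+\delta}(z)\subset D$,
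the function $u$ lies above the radial $p$-harmonic function which equals $1$ on
$\partial B_1(z)$ and $0$ on $\partial B_{1+\delta}(z)$. Hence
$0\le1-u\le C\dist(\cdot,\partial\Omega)$. By the interior estimates, $\nabla u$
is bounded near $\partial\Omega$. Since $u$ is locally Lipschitz, $\nabla u$ is
bounded in $D$.

Suppose that $\ell>0$. We choose $x_k\to x_0\in\partial\Omega$ and
$y_k\to y_0$ in $\overline\Omega$ with
$\nabla u(x_k)\cdot(y_k-x_k)\to\ell$, and we put
$$
e=y_0-x_0,\qquad d_k=\dist(x_k,\partial\Omega),\qquad
v_k(z)=\frac{u(x_k+d_kz)-1}{d_k}.
$$
By convexity, for $t\ge0$ and $td_k<1$ the domain $\Omega$ contains the ball with
center $x_k+td_k(y_k-x_k)$ and radius $(1-td_k)d_k$. So, on every compact subset
of the connected open set $Z=\bigcup_{t\ge0}B_1(te)$, the functions $v_k$ are
defined and $p$-harmonic for large $k$. They are locally uniformly bounded, and a
subsequence converges in $C^1_{\rm loc}(Z)$ to a $p$-harmonic function $v\le0$.
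For $z\in Z$ we have
$$
e\cdot\nabla v(z)=\lim_{k\to\infty}\nabla u(x_k+d_kz)\cdot(y_k-x_k-d_kz)\le\ell,
$$
with equality for $z=0$. Near a point where equality holds, $\nabla v\ne0$, so
$e\cdot\nabla v$ solves a linear uniformly elliptic equation without zero order
term there. By the strong maximum principle, the set where equality holds is
open. Hence $e\cdot\nabla v\equiv\ell$ in $Z$. It follows that
$v(te)=v(0)+\ell t>0$ for large $t$, contrary to $v\le0$.
\end{proof}

\end{document}
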